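\documentclass[UKenglish]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\PPA}{\ensuremath{\mathsf{PPA}}}
\newcommand{\PPAk}[1]{\ensuremath{\mathsf{PPA}\text{-}#1}}
\newcommand{\Seq}[1]{\ensuremath{\mathsf{SeqPPA}\text{-}#1}}
\newcommand{\NS}[1]{\ensuremath{#1}\textsc{-Necklace-Splitting}}
\newcommand{\DM}[1]{\textsc{Degree-mod-}\ensuremath{#1}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\flow}{flow}
\DeclareMathOperator{\rd}{read}
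\DeclareMathOperator{\own}{own}
\DeclareMathOperator{\test}{test}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator*{\med}{median}

\title{The Complexity of Splitting Necklaces\\ Among Any Number of Thieves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Alon, $k$ thieves can always share a necklace with $n$ colours fairly using $(k-1)n$ cuts. Filos-Ratsikas and Goldberg [STOC'19] proved that finding the cuts is \PPA-complete for $k=2$, and asked what happens for other $k$. We determine the complexity for every $k$, under many-one reductions. Alon's proof treats the prime divisors of $k$ one after the other, in any order, and so yields an algorithm that calls \PPAk{p} once for each prime $p\mid k$. We show that this describes the problem exactly: it is complete for the class of problems that can be solved by such a sequence of calls in \emph{every} order. In particular, the problem is \PPAk{k}-hard for all $k$, it is \PPAk{p}-complete for every power of a prime $p$, and a single necklace for six thieves can encode a \PPA{} instance and a \PPAk{3} instance at once. The reduction views coalitions of thieves as processors in an anonymous network, and shows that every fair splitting has to retrace a recursion like Alon's.
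\end{abstract}

\section{Introduction}
The \emph{Necklace Splitting theorem} is a basic result of fair division. It says that $k$ thieves can divide an open necklace with $n$ types of beads so that all of them get the same number of beads of each type, using only $(k-1)n$ cuts~\cite{GW,AW,Alon}. Alon's proof has two parts. A topological argument covers prime $k$. The general case follows by recursion: six thieves can first halve the necklace and then split each half in three, or they can do it the other way round.

The theorem defines a \emph{total search problem}, and one would like to know which subclass of $\mathsf{TFNP}$ captures it. For two thieves the answer is \PPA~\cite{FG19}. Schnider, Stalder and Weber~\cite{SSW}, continuing~\cite{BSW}, asked whether splitting \emph{separable} necklaces captures the much smaller class $\mathsf{UEOPL}$. They found that it is polynomial-time solvable, even for unfair shares. Here we take up the corresponding question for unrestricted necklaces and more thieves. Filos-Ratsikas and Goldberg~\cite{FG19} raised it and proposed Papadimitriou's classes \PPAk{k}~\cite{Pap} as candidates. Membership in \PPAk{k} is known for prime powers, and under Turing reductions for all $k$~\cite{FHSZ21}. We know of no published hardness result for necklaces with more than two thieves.

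For composite $k$ it is not even clear what to expect. The six thieves have two different recursions at their disposal, and possibly many other solutions, which might make their task easier than that of two or three thieves. We show that the choice between the recursions is the only freedom that helps them.

\subsection{Results}
Throughout, $k\geq2$ is fixed, and constants may depend on $k$.

\begin{definition}[\NS{k}]
A \emph{necklace} is a sequence of \emph{beads} in $n$ \emph{colours}, each colour occurring a multiple of $k$ times. A \emph{splitting} gives every bead to one of the thieves $1,\ldots,k$. A \emph{cut} is a place between two neighbouring beads with different owners. The problem is to find a splitting with at most $(k-1)n$ cuts in which all thieves get equally many beads of each colour.
\end{definition}

\begin{definition}[\Seq{k}]
For primes $p_1,\ldots,p_m$, let $\PPA[p_1,\ldots,p_m]$ be the class of $\mathsf{TFNP}$ problems solved by a polynomial-time algorithm that makes $m$ oracle calls, the $t$-th one to a \PPAk{p_t}-complete problem. Queries may depend on earlier answers, and the algorithm must succeed for all valid answers. The class \Seq{k} is the intersection of the classes $\PPA[p_1,\ldots,p_m]$ over all orderings $p_1,\ldots,p_m$ of the distinct prime divisors of $k$.
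\end{definition}

For example, $\Seq{6}=\PPA[2,3]\cap\PPA[3,2]$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $k\geq2$, \NS{k} is \Seq{k}-complete under polynomial-time many-one reductions.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $k\geq 2$.
\begin{enumerate}[(i)]
\item \NS{k} is \PPAk{k}-hard, and it is \PPAk{k}-complete under Turing reductions.
\item If $k$ is a power of a prime $p$, then \NS{k} is \PPAk{p}-complete.
\item The problem of solving, at once, one \PPAk{p} instance for every prime $p\mid k$ many-one reduces to \NS{k}.
\item If every prime divisor of $k$ divides $k'$, then \NS{k} many-one reduces to \NS{k'}.
\end{enumerate}
\end{corollary}

The class \PPAk{k} amounts to a \emph{single} call to \PPAk{p} for \emph{one} prime $p\mid k$. By (iii), the proposed \PPAk{6}-completeness for six thieves can thus hold under many-one reductions only if one such call can solve a \PPA{} instance and a \PPAk{3} instance together.

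\subsection{Related Work}
The classes \PPAk{k} were studied by G\"o\"os, Kamath, Sotiraki and Zampetakis~\cite{GKSZ} and by Hollender~\cite{Hol}. The work closest to ours is by Filos-Ratsikas, Hollender, Sotiraki and Zampetakis. In~\cite{FHSZ21} they prove the membership results mentioned above and list hardness as open. In~\cite{FHSZ23} they show that the continuous problem, \emph{consensus-$1/k$-division}, is $\mathsf{PPAD}$-hard for $k=3$ at inverse-exponential precision. That precision is too fine to say anything about necklaces. Necklace splitting reduces to consensus-$1/k$-division at inverse-polynomial precision~\cite{FG18,FHSZ21}, so our hardness results hold for that problem as well.

For two thieves, hardness persists for constant precision~\cite{DFHM}, while efficient algorithms exist if more cuts are allowed~\cite{AG}. Unequal ratios between two shares are studied in~\cite{GL}.

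\subsection{Proof Techniques}
The reductions for two thieves~\cite{FG18,FG19,FHSZ23} simulate an arbitrary symmetric circuit that sees the whole splitting. For six thieves this cannot be the plan. In a recursive solution, the first halving is independent of everything that happens inside the halves. Moreover, by a theorem of \"Ozaydin~\cite{Oz}, there are symmetric test maps without zeros when $k$ is not a prime power, whereas a fair splitting always exists.

We therefore compute with what a single cut can see, namely the total share of the \emph{coalition} of thieves to its left within a short stretch of the necklace. The splitting decides the order of the thieves in each stretch, and may do so differently for every gate. In Section~\ref{sec:simulation} we overcome this by letting each stretch serve several gates, in all combinations. Some set of orders is then available to all gates, and the coalitions can detect which one. This turns them into an anonymous network of processors.

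In Section~\ref{sec:hardness} we show that this network always contains a tree of nested coalitions in which siblings can talk to each other and to their descendants. This is the recursion that the splitting has chosen. If a group of siblings manages to single out some of its members, it can make a colour unfair. We give each group of $r$ siblings a \PPAk{p} instance with $p\mid r$, and a protocol that breaks their symmetry unless it finds a solution. Solutions are passed down the tree, where they determine the next instances.

Several ingredients are borrowed. Colours acting as gates, reference regions, and redundancy against stray cuts come from~\cite{FG18,FG19,FHSZ23}. Evaluating circuits at many sample points is due to~\cite{DGP}, and taking medians there to~\cite{FGHS}. Folding a long interval into a cube is a form of the snake embedding of~\cite{CDT}, and drawing a counting argument in a planar grid follows~\cite{CD,FHSZ21}. In Appendix~\ref{app:field} we adapt the way Avvakumov, Karasev and Skopenkov~\cite{AKS} adjust degrees by binomial coefficients and iterate the resulting map. The task given to the siblings resembles \emph{weak symmetry breaking} in distributed computing~\cite{CR}.

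\section{Preliminaries}
The class \PPAk{k} is defined by the problem of finding, in a bipartite graph described by a circuit, a second vertex whose degree is not divisible by $k$. We use the following version.

\begin{definition}[\DM{P}]
The input is a circuit that gives, for every vertex in $\{0,\ldots,2^m-1\}$, a list of vertices of the opposite parity. Two vertices are adjacent if each lists the other, and vertex $0$ has degree $1$. The task is to find a vertex other than $0$ whose degree is not divisible by $P$.
\end{definition}

Up to the treatment of inconsistent lists, this is \textsc{Bipartite-mod-}$P[\#1]$ of~\cite{Hol}.

\begin{theorem}[Known results]\label{thm:known}
Let $p$ be a prime.
\begin{enumerate}[(a)]
\item For every $d\geq1$, \DM{p^d} is \PPAk{p}-complete~\cite{Hol}.
\item \PPAk{p} is closed under polynomial-time Turing reductions~\cite{GKSZ,Hol}.
\item \PPAk{k} consists of the problems solvable by one call to \PPAk{q}, for a prime $q\mid k$ that may depend on the input~\cite{GKSZ,Hol}.
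\item \NS{p} is in \PPAk{p}~\cite{FHSZ21}.
\end{enumerate}
\end{theorem}

Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main}, part (c), and the definition of \Seq{k}. The easy half of Theorem~\ref{thm:main} is Alon's recursion.

\begin{lemma}\label{lem:member}
\NS{k} is in \Seq{k}.
\end{lemma}
\begin{proof}
If $k=k_1k_2$, split the necklace among $k_1$ groups, and let each group concatenate its pieces and split them among $k_2$ thieves. This uses at most $(k_1-1)n+k_1(k_2-1)n=(k-1)n$ cuts. Given an ordering of the prime divisors, apply this repeatedly, removing all factors $p_1$ first, then all factors $p_2$, and so on. By (b) and (d), all the work for $p_t$ can be done in one call to \PPAk{p_t}.
\end{proof}

We write $e_a$ for the $a$-th unit vector of $\Reals^k$ and $v(S)=\sum_{a\in S}v_a$. Norms without a subscript are maximum norms, and $\clip$ is the projection of $\Reals$ onto $[0,1]$. A \emph{coalition} is a non-empty proper subset of $[k]$. An \emph{order} $\pi=(\pi_1,\ldots,\pi_k)$ lists all thieves. Its \emph{prefixes} are the coalitions $\{\pi_1,\ldots,\pi_j\}$. For a prefix $S$ we put
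\[
\last(\pi,S)=\pi_{|S|},\qquad \nxt(\pi,S)=\pi_{|S|+1},\qquad \partial(\pi,S)=e_{\last(\pi,S)}-e_{\nxt(\pi,S)}.
\]
For a measure $\nu$ on orders and a function $f$ on coalitions, let
\[
\flow(\nu,f)=\sum_\pi\nu(\pi)\sum_{S\text{ prefix of }\pi}f(S)\,\partial(\pi,S)\ \in\Reals^k .
\]

Coalitions have no fixed names, and they identify themselves using frames. A \emph{frame} is a list of $k$ probability vectors on $[k]$. It is \emph{clean} if it is a permutation of $e_1,\ldots,e_k$. Given $C$ frames $(m_{c,1},\ldots,m_{c,k})$, the \emph{label} of a coalition $S$ is
\[
w(S)=\big(m_{c,j}(S)\big)_{c\in[C],\,j\in[k]}\in[0,1]^{C\times k}.
\]
The \emph{name} of $S$ in a clean frame $c$ is $\{j: m_{c,j}(S)=1\}$.

\section{Simulating Networks by Necklaces}\label{sec:simulation}
We proceed in two steps. We first realise systems of equations with adversarial coefficients, and then use them to run programs reliably.

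\subsection{Wire Systems}
\begin{definition}[Wire system]
A \emph{wire system} has a number $C$ of frames, $\Lambda$ \emph{layers}, and a list of \emph{wires}, $g$ of which are \emph{grounded}. Put $B=\Lambda+1$. Every wire $i$ is \emph{driven} by a non-empty set of layers, has some non-grounded wires as \emph{inputs}, and has a \emph{rule} $f_i$. A rule maps a size in $[k-1]$, a label, and one number in $[-kB,kB]$ per input to a number in $[0,1]$.

An \emph{$\eps$-state} consists of
\begin{enumerate}[(i)]
\item $C$ frames, all but at most $(k-1)g$ of them clean,
\item for every layer $\tau$, a measure $\mu_\tau$ on orders with $|\mu_\tau(\{\pi:\pi_1=a\})-1/k|\leq\eps$ for all $a\in[k]$,
\item for every wire $i$, a vector $v_i\in\Reals^k$, equal to $0$ if $i$ is grounded, such that
\[
\Big\|v_i-\flow\Big(\sum\nolimits_{\tau\text{ drives }i}\mu_\tau,\ f_i\Big)\Big\|_1\leq\eps .
\]
\end{enumerate}
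Here $f_i(S)$ is the rule evaluated at $|S|$, $w(S)$, and the values $v_{i'}(S)\in[-kB,kB]$ of its inputs $i'$.
\end{definition}

\begin{proposition}\label{prop:wires}
Consider wire systems in which $C$, the number of inputs of a wire, and the number of wires driven by a layer are bounded by constants. Let the rules be $K$-Lipschitz and polynomial-time computable on rationals. In time polynomial in the size of the system, $K$ and $1/\eps$, one can construct a necklace such that every solution of \NS{k} yields an $\eps$-state in polynomial time.
\end{proposition}
\begin{proof}
Assume $\eps<1$. Each layer will consist of $M$ \emph{blocks}. There is one colour for every block, layer, wire and frame. Let $F$ be $k-1$ times the number of colours that are not block colours. Fix an integer $N\geq4k\Lambda(KkBF+1)/\eps$. We choose $M$ below.

\paragraph{Gauges.} A \emph{gauge} is a stretch of $N$ \emph{rounds}. A round consists of some \emph{own beads}, followed by one \emph{probe} for every block that reads the gauge. A non-grounded wire has one gauge, with $kBM$ own beads of the wire's colour per round. A frame has $k$ consecutive gauges, with one own bead of the frame's colour per round. A block of layer $\tau$ reads all gauges of frames, and the gauges of all inputs of the wires driven by $\tau$. Number these gauges $0,\ldots,q-1$ and put $Z=(N+1)^q$. Since $q$ is bounded, the largest value $Z_{\max}$ of $Z$ is polynomial. Fix $M\geq4kZ_{\max}F/\eps$ with $M\equiv1\pmod k$.

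\paragraph{Blocks.} A \emph{cell} of a block consists of two beads of the block's colour with a \emph{filling} between them. Each probe of the block in its $l$-th gauge is a run of $(N+1)^l$ cells, which makes $Z-1$ probe cells in total. The block also has a stretch of its own. It consists of a \emph{header} of $k$ beads of the layer's colour, followed by a \emph{body} of $(k-1)Z+1$ cells.

Every $x\in[(k-1)Z]$ can be written uniquely as
\begin{equation}\label{eq:position}
x=jZ-\sum_{l<q}n_l(N+1)^l,\qquad j\in[k-1],\quad n_l\in\{0,\ldots,N\}.
\end{equation}
For a wire $i$ driven by $\tau$, evaluate $f_i$ at size $j$, using $n_l/N$ for a gauge of a frame and $B(j-kn_l/N)$ for the gauge of an input. Multiply by $N$ and round down, and call the result $H_i(x)$. Put $H_i(0)=H_i((k-1)Z+1)=0$. The filling of a probe cell contains $N$ beads of colour $i$. The filling of the $x$-th body cell contains $N+H_i(x)-H_i(x-1)\geq0$ of them. The $kZ$ cells of the block thus contain $kZN$ beads of colour $i$.

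The necklace is the concatenation of all frames, all wire gauges and all block stretches. It has polynomial length, and every colour occurs a multiple of $k$ times. Consider any solution.

\paragraph{Good blocks.} Every thief gets $2Z$ beads of a block's colour, and the probes hold only $2Z-2$. So every body contains at least $k-1$ cuts. Setting these aside leaves at most $F$ cuts. Call a block \emph{good} if its stretch contains exactly $k-1$ cuts and none of its probes contains a cut. At most $F$ blocks are not good.

The body of a good block falls into $k$ pieces, whose owners form an order $\pi$. Every thief needs an even number of the body's beads of the block's colour, so no cut lies inside a cell, and every thief owns $Z$ cells of the block. Let $S_j$ be the prefix of size $j$. Then the number $x_j$ of body cells before the $j$-th cut is given by~\eqref{eq:position}, where $n_l$ counts the block's probes in gauge $l$ that are owned by $S_j$. From the block's fillings, thief $\pi_j$ gets $ZN+H_i(x_j)-H_i(x_{j-1})$ beads of colour $i$, where $x_0$ and $x_k$ are the ends of the body. The \emph{surplus} of the thieves over $ZN$ is therefore the vector
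\[
\sum_{j<k}H_i(x_j)\,\partial(\pi,S_j).
\]
For a block that is not good, the surplus has $1$-norm at most $2kZN$.

\paragraph{The state.} Let $m_{c,j}$ be the distribution of the own beads of the $j$-th gauge of frame $c$ among the thieves. Let $\mu_\tau(\pi)$ be the number of good blocks of $\tau$ with order $\pi$, divided by $M$. Let $v_i$ be the total surplus of colour $i$ over all blocks of the layers driving $i$, divided by $MN$.

Every thief gets $M$ beads of the colour of $\tau$, and the header of a good block belongs to $\pi_1$. This gives (ii), with error at most $F/M$.

Fairness of colour $i$ gives $v_i=0$ if $i$ is grounded. Otherwise it gives $v_i(S)=B(|S|-k\varrho)$, where $\varrho$ is the fraction of the own beads of its gauge that $S$ holds. A round without a cut has a single owner, and a gauge contains at most $F$ cuts. So for a good block, $n_l/N$ differs by at most $F/N$ from the fraction of own beads that $S_j$ holds in gauge $l$. Hence $|H_i(x_j)/N-f_i(S_j)|\leq(KkBF+1)/N$, and the error in (iii) is at most
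\[
2k\Lambda(KkBF+1)/N+2kZ_{\max}F/M\leq\eps.
\]

For (i) we locate the remaining cuts. All entries of $v_i$ are at most $\Lambda+\eps/2<B$. So every thief gets an own bead of each wire gauge, and that gauge contains at least $k-1$ cuts. Next, fix a layer, and join two thieves whenever a cut inside one of its headers separates them. A connected component $S$ of this graph owns only whole headers, so $k$ divides $|S|M$. Thus $S=[k]$, and these headers contain at least $k-1$ cuts. This leaves at most $(k-1)(C+g)$ cuts for the frames. Every frame needs $k-1$ cuts, and a frame with exactly $k-1$ cuts is clean. This proves (i).
\end{proof}

\subsection{Programs for Coalitions}
Let $T$ and $S$ be coalitions that are nested or disjoint, possibly equal. Let $E(T,S)$ be the set of orders $\pi$ that have $T$ as a prefix and for which $S$ contains exactly one of $\last(\pi,T)$ and $\nxt(\pi,T)$. Note that $E(S,S)$ is the set of orders with prefix $S$.

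\begin{definition}[Repertoire]
A \emph{repertoire} $\Rep$ is a set of orders such that every thief comes first in at least one of them. The prefixes of its orders are its \emph{processors}. There is a \emph{link} $T\to S$ if $T$ and $S$ are nested or disjoint processors and $E(T,S)$ meets $\Rep$. A non-empty set $H\subseteq[k]$ is a \emph{head} if every order in $\Rep$ that starts with a member of $H$ lists all of $H$ first.
\end{definition}

\begin{definition}[Program]
A \emph{program} is a list of \emph{registers}, some of which are \emph{alarms}. Every processor $S$ holds a value $z_\rho(S)\in[0,1]$ in every register $\rho$. Each register has one of two kinds of instruction, and instructions may refer to each other cyclically.
\begin{itemize}
\item \emph{Local:} a $[0,1]$-valued function of $|S|$, $w(S)$, the bit saying whether $S$ is a head, and two values $z_{\rho'}(S)$ and $z_{\rho''}(S)$. The function is defined for all values of the bit in $[0,1]$. It is polynomial-time computable on rationals, with a Lipschitz constant given in unary.
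\item \emph{Gather:} the value $\max\{z_{\rho'}(T): T\to S\}$.
\end{itemize}
A \emph{$\delta$-run} consists of a repertoire, $C$ frames of which more than half are clean, and register values that are within $\delta$ of their instructions. An alarm $\rho$ \emph{goes off} if some $\pi\in\Rep$ has a prefix $T$ with $z_\rho(T)\geq3/4$ such that $z_\rho(S)\leq1/4$ for every processor $S$ containing $\nxt(\pi,T)$. A run is \emph{quiet} if no alarm goes off.
\end{definition}

\begin{proposition}\label{prop:programs}
For every constant $A$ there is a constant $C$ with the following property. Given $\delta>0$ and a program with $C$ frames and at most $A$ alarms, one can construct a necklace, in time polynomial in the program and $1/\delta$, such that every solution of \NS{k} yields a quiet $\delta$-run in polynomial time.
\end{proposition}
\begin{proof}
Let $\kappa=k!$ and $C=2(k-1)\kappa A+1$. We build a wire system with at most $\kappa A$ grounded wires, so that most frames are clean in every state. We apply Proposition~\ref{prop:wires} with a sufficiently small inverse-polynomial $\eps$.

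\paragraph{Layers.} The layers are the sets of at most $\kappa^{\kappa+1}$ registers. Consider any $\eps$-state. For a set $u$ of registers let $\nu_u=\sum_{\tau\supseteq u}\mu_\tau$, which can only decrease as $u$ grows. For $0\leq j\leq\kappa$ define
\[
U_j=\{u:|u|\leq\kappa^j\},\qquad \sigma_j(\pi)=\min_{u\in U_j}\nu_u(\pi),\qquad \theta_j=(10\kappa)^{j-\kappa-1},\qquad \Rep_j=\{\pi:\sigma_j(\pi)\geq\theta_j\}.
\]
Pick a minimising set for each of the $\kappa$ orders, and let $u_j$ be their union. Then $|u_j|\leq\kappa^{j+1}$ and $\mu_{u_j}\leq\nu_{u_j}\leq\sigma_j$. By property (ii) of a state, every thief comes first in an order of $\mu_{u_j}$-measure at least $1/(2\kappa)\geq\theta_j$. So every $\Rep_j$ is a repertoire.

The $\kappa+1$ non-empty sets $\Rep_0\supseteq\cdots\supseteq\Rep_\kappa$ cannot all differ. Fix $j\in[\kappa]$ with $\Rep_{j-1}=\Rep_j$, and write $\Rep=\Rep_j$, $U=U_j$, $\theta=\theta_j$ and $u^*=u_{j-1}\in U$. For every set $E$ of orders,
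\begin{equation}\label{eq:gap}
\begin{aligned}
&\nu_u(E)\geq\theta\ \text{ for all }u\in U &&\text{if $E$ meets $\Rep$},\\
&\nu_{u^*}(E)\leq\kappa\theta_{j-1}=\theta/10 &&\text{otherwise}.
\end{aligned}
\end{equation}
We do not know $j$ in advance. We therefore build the following wires once for every $j\in[\kappa]$, on the same layers and frames, and analyse only the copy for the right $j$.

\paragraph{Variables.} A \emph{variable} $\xi$ has a \emph{home} $u\in U$ and a rule $\varphi_\xi$. It is implemented by one wire $(\xi,c,I)$ for every frame $c$ and every possible name $I$. This wire is driven by the layers containing $u$, and its rule is $\chi_{c,I}\cdot\varphi_\xi$, where
\[
\chi_{c,I}=\prod_{l\in I}w_{c,l}\prod_{l\notin I}(1-w_{c,l}).
\]
If $c$ is clean, then $\chi_{c,I}$ is $1$ at the coalition $T$ named $I$ and $0$ at all others. Let $S$ be nested with or disjoint from $T$. Then the non-zero numbers $\partial(\pi,T)(S)$ all have the same sign, so
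\begin{equation}\label{eq:wire}
|v_{\xi,c,I}(S)|=\varphi_\xi(T)\,\nu_u(E(T,S))\pm\eps .
\end{equation}
For every $u\in U$ we create a variable $1_u$ with home $u$ and the constant rule $1$. Define the rule
\[
\rd_{c,I}(\xi)=\min\left\{1,\ \frac{|v_{\xi,c,I}|}{\max\{\theta,|v_{1_u,c,I}|\}}\right\},
\]
where $u$ is the home of $\xi$. By~\eqref{eq:wire}, its value at $S$ is at most $\varphi_\xi(T)+2\eps/\theta$. If $E(T,S)$ meets $\Rep$, then by~\eqref{eq:gap} it is also at least $\varphi_\xi(T)-2\eps/\theta$.

For a family $r=(r_{c,I})$ of functions let $\own[r]=\med_c\sum_I\chi_{c,I}\,r_{c,I}$. At $S$, this lies between the least and the greatest of the values $r_{c,I}(S)$ with $c$ clean and $I$ the name of $S$ in $c$. Put $\rd(\xi)=\own[\rd_{c,I}(\xi)]$. Then $\rd(\xi)\leq\varphi_\xi+O(\eps)$ at every coalition, and $\rd(\xi)=\varphi_\xi\pm O(\eps)$ at every processor.

\paragraph{Tests.} Let $(o_u)_{u\in U}$ be functions of the size, the label and constantly many wires. Go through $U$ in some fixed sequence, and create a variable with home $u$ for each $u$. Its rule is the minimum of $\rd(\xi)$ for the previous variable $\xi$, if there is one, and $\clip(2o_u/\theta-1/2)$. Let $\test(o_u)$ be $\rd(\xi)$ for the last variable $\xi$.

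Suppose that $o_u(S)=\nu_u(E)\pm\theta/10$ for all $u$, for some set $E$ of orders. If $E$ misses $\Rep$, then the clipped term for $u^*$ is $0$, so the test is $O(|U|\eps)$ at $S$. If $E$ meets $\Rep$ and $S$ is a processor, then all clipped terms are $1$, so the test is $1-O(|U|\eps)$. We use three kinds of tests. Here $\Lambda_u$ is the number of layers containing $u$.
\begin{itemize}
\item $\mathrm{alive}=\test(\own[\,|v_{1_u,c,I}|\,])$ has $E=E(S,S)$. It tells every coalition whether it is a processor.
\item $\mathrm{link}_{c,I}=\test(|v_{1_u,c,I}|)$ has $E=E(T,S)$, if $c$ is clean and $I$ names a coalition $T$ nested with or disjoint from $S$. It tells a processor $S$ whether $T\to S$.
\item $\mathrm{nohead}=\test(\Lambda_u|S|/k-\own[\,|v_{1_u,c,I}|\,])$ has as $E$ the orders that start in $S$ but do not have prefix $S$, by property (ii) of a state. It tells a processor whether it is a head.
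\end{itemize}

\paragraph{Registers and alarms.} A register $\rho$ becomes a variable with home $\{\rho\}$. For a local instruction, its rule is the given function, applied to the size, the label, $1-\mathrm{nohead}$, $\rd(\rho')$ and $\rd(\rho'')$. For a gather instruction, its rule is $\own[r]$ with
\[
r_{c,J}=\max\big\{\min\{\mathrm{link}_{c,I},\rd_{c,I}(\rho')\}: I\text{ nested with or disjoint from }J\big\}.
\]
By the estimates above, the values $z_\rho(S)=\varphi_\rho(S)$ form a $\delta$-run with repertoire $\Rep$.

For every alarm $\rho$ we add a grounded wire, driven by all layers, with rule
\[
f=\clip\big(3\min\{\mathrm{alive},\rd(\rho)\}-1\big).
\]
Suppose that $\rho$ goes off, as witnessed by $\pi$ and $T$. Let $X$ be the union of the processors $S$ with $z_\rho(S)>1/4$. Then $f(S)=0$ unless $S\subseteq X$, and for $S\subseteq X$ all numbers $\partial(\pi',S)(X)$ are non-negative. Moreover, $f(T)=1$ and $\partial(\pi,T)(X)=1$. Hence $\flow(\nu_\emptyset,f)(X)\geq\nu_\emptyset(\pi)\geq\theta>\eps$, which is impossible for a grounded wire. So the run is quiet.

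Finally, there are polynomially many layers. Each has constantly many subsets, and each subset is the home of constantly many variables. All rules have constantly many inputs and polynomial Lipschitz constants. Thus Proposition~\ref{prop:wires} applies.
\end{proof}

\section{Hardness of the Search Problem}\label{sec:hardness}
It remains to write a program whose quiet runs solve a given problem in \Seq{k}. The number of alarms has to be fixed before the number of frames, so it must depend on $k$ alone.

\subsection{Structure of Repertoires}
Fix a repertoire $\Rep$. All singletons and $[k]$ are heads, and every head other than $[k]$ is a processor. Two intersecting heads are nested, since an order starting in their intersection lists each of them first. So the heads form a tree. The \emph{children} of a head $H$ with $|H|\geq2$ are the maximal heads properly contained in $H$, and they partition $H$. A set \emph{splits} $H$ if it contains some but not all members of $H$.

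\begin{lemma}\label{lem:reach}
Let $G$ be a child of a head $H$, and let $T$ be a processor that splits $H$. Then there is a path of links from $G$ to $T$ whose vertices, except possibly $T$, are proper subsets of $H$.
\end{lemma}
\begin{proof}
We use induction on $|H|$, and say \emph{reaches} for the existence of such a path. Call a union $K$ of children \emph{connected} if each child in $K$ reaches every child in $K$ and every processor that splits $K$.

A single child $G$ is connected. This is trivial if $|G|=1$. Otherwise take $\pi\in\Rep$ starting in $G$. Then $G$ has a link to its own child containing $\last(\pi,G)$, and the induction hypothesis applies to that child.

Partition $H$ into as few connected sets as possible, and suppose that there are at least two. For each part $K$, choose $\pi_K\in\Rep$ starting in $K$, and let $T_K$ be its longest prefix contained in $K$. If $K$ is a child, then $T_K=K$. Otherwise $K$ is not a head, and we choose $\pi_K$ so that $T_K$ splits $K$. In both cases, all children in $K$ reach $T_K$.

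Since $H$ is a head, $\nxt(\pi_K,T_K)$ lies in another part $K^+$, and $T_K$ has a link to the child containing this thief. The map $K\mapsto K^+$ has a cycle. Let $K^*$ be the union of the parts on it. All children in $K^*$ reach each other. Let $T$ be a processor that splits $K^*$. If $T$ splits a part on the cycle, it is reached. If not, then $T$ contains some part $K$ on the cycle and is disjoint from $K^+$, so $T_K\to T$. Thus $K^*$ is connected, which contradicts the choice of the partition. Hence $H$ is connected.
\end{proof}

Call a head \emph{balanced} if its children have equal size, and \emph{well placed} if all heads that properly contain it are balanced.

\begin{lemma}\label{lem:confine}
Let $H$ be a well-placed head. If one of the first $|H|$ thieves of $\pi\in\Rep$ belongs to $H$, then all of them do.
\end{lemma}
\begin{proof}
If $\pi_1\in H$, this is the definition of a head. Otherwise consider the smallest head that contains $H$ and $\pi_1$. Its child containing $\pi_1$ is disjoint from $H$. This child is as large as the child containing $H$, and $\pi$ lists it first. So none of the first $|H|$ thieves is in $H$.
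\end{proof}

In particular, if $T$ is a processor with $|T|<|H|$, and $T$ meets $H$ or has a link to a subset of $H$, then $T\subsetneq H$.

\subsection{Subroutines}
A head $H$ with $|H|\geq 2$ has \emph{type} $(\ell,s)$ if $|H|=\ell$ and its largest children have size $s$. These children are its \emph{players}. They are exactly the heads of size $s$ inside $H$. From now on, $\delta$ is always sufficiently small.

\begin{lemma}[Broadcast]\label{lem:broadcast}
Given $(\ell,s)$ and a register $\rho$, one can add constantly many registers, including a register $\bar\rho$, with the following property. In every $\delta$-run and for every well-placed head $H$ of type $(\ell,s)$, all processors $T\subsetneq H$ have
\[
z_{\bar\rho}(T)=\max\{z_\rho(G): G\text{ a player of }H\}\pm O(\delta).
\]
\end{lemma}
\begin{proof}
Heads of size $s$ start with $z_\rho$, and all other processors start with $0$. Then repeat $2^k$ times: gather, and reset the value to $0$ at processors of size at least $\ell$. Every processor has a link to itself. By Lemma~\ref{lem:reach}, the value of every player arrives at $T$. By Lemma~\ref{lem:confine}, no value from outside $H$ does.
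\end{proof}

\begin{lemma}[Veto]\label{lem:veto}
Given $(\ell,s)$ and a register $\rho$, one can add constantly many registers, including one alarm, with the following property. Let $H$ be a well-placed head of type $(\ell,s)$ in a $\delta$-run, and suppose that $z_\rho$ is within $1/10$ of $0$ or $1$ at each of its players. Let $X$ be the union of the players with value near $1$. If $\emptyset\neq X\neq H$, then the alarm goes off.
\end{lemma}
\begin{proof}
For all $c,j$, broadcast $\min\{z_\rho,w_{c,j}\}$, and call the result $b_{c,j}$. The alarm is $0$ at processors of size at least $\ell$. At the others it is
\[
\med_c\ \min_j\ \max\{1-w_{c,j},\,b_{c,j}\},
\]
computed by constantly many minima and maxima. If $c$ is clean and $m_{c,j}=e_a$, then at processors $T\subsetneq H$ the value $b_{c,j}$ indicates whether $a\in X$. So the alarm at $T$ indicates whether $T\subseteq X$, with error $1/10+O(\delta)$.

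Take $\pi\in\Rep$ starting in $X$, and let $T$ be its longest prefix contained in $X$. Then $\nxt(\pi,T)\in H\setminus X$. By Lemma~\ref{lem:confine}, a processor containing this thief has size at least $\ell$ or lies inside $H$. In both cases its alarm value is below $1/4$.
\end{proof}

The next two lemmas let a processor evaluate circuits and store a point of an exponentially long interval. They are proved in Appendix~\ref{app:tools}.

\begin{lemma}[Evaluation]\label{lem:eval}
Let $1/\eta$ be an integer, and let $\Psi:\{0,\eta,\ldots,1\}^m\to[0,1]$ be given by a Boolean circuit. Given $m$ registers, one can add polynomially many registers in $|\Psi|$ and $1/\eta$, including an output, such that the following holds in every $\delta$-run with $\delta$ below some inverse polynomial. At a processor with input values $z$, the output is within $\eta$ of the interval spanned by the values $\Psi(z')$ with $\|z'-z\|\leq\eta$.
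\end{lemma}

For $q=(q_0,\ldots,q_n)\in[0,1]^{n+1}$, put $\phi_0=|q_0-\frac12|$ and $\phi_j=\min\{q_j,1-q_j\}$ for $j\geq1$. Define
\[
\psi_1(q)=q_0-\tfrac12,\qquad \psi_j(q)=\phi_{j-1}-\max_{l\leq j-2}\phi_l\quad(2\leq j\leq n).
\]

\begin{lemma}[Snake]\label{lem:snake}
Let $L=2^n+1$. There is a path $\Gamma:[0,L]\to[0,1]^{n+1}$ with the following properties.
\begin{enumerate}[(a)]
\item $\|\Gamma(x)-\Gamma(x')\|\geq\min\{1,|x-x'|\}/4$. Given a point within $1/10$ of the path, the parameter of a nearest point on the path can be computed in polynomial time.
\item The coordinate $\Gamma_0$ grows linearly from $0$ to $\frac12$ on $[0,1]$, equals $\frac12$ on $[1,L-1]$, and grows linearly to $1$ on $[L-1,L]$.
\item If $|q_j-\clip(q_j+\psi_j(q))|\leq\eps$ for all $j\geq1$, then $q$ is within $(n+1)\eps$ of the path.
\end{enumerate}
\end{lemma}

\subsection{Breaking the Symmetry}
Let $V=\{\alpha\in\Cx^r:\sum_i\alpha_i=0\}$, with the symmetric group $\Sigma_r$ permuting coordinates. Here $\|\alpha\|$ is the largest absolute value of a real or imaginary part of a coordinate. The following proposition provides the protocol of $r$ players. In it, $y$ stands for the tuple of their labels and $x$ for a state that they share. We prove it in Appendix~\ref{app:field}.

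\begin{proposition}\label{prop:field}
Let $p$ be a prime dividing $r$, and let $Y$ be a compact metric space with a free action of $\Sigma_r$ by isometries. There are $d\geq1$, $\gamma>0$ and a finite set of continuous maps $Y\times[0,1]^{2d}\to V\times\Reals^{2d}$, called \emph{tiles}, with the following property. For every instance of \DM{p^d} and every integer $L$ that is at least twice its number of vertices, there is a continuous map $(\alpha,\beta):Y\times[0,L]^{2d}\to V\times\Reals^{2d}$ such that:
\begin{enumerate}[(a)]
\item $\alpha(gy,x)=g\alpha(y,x)$ and $\beta(gy,x)=\beta(y,x)$ for all $g\in\Sigma_r$.
\item Over every unit cube of the grid, the map is a translate of a tile, which can be identified in polynomial time.
\item $\beta_i(y,x)\geq0$ if $x_i=0$, and $\beta_i(y,x)\leq0$ if $x_i=L$.
\item If $\|\alpha(y,x)\|<\gamma$ and $\|\beta(y,x)\|<\gamma$, then $x_1\in[2v,2v+1]$ for a solution $v$ of the instance.
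\end{enumerate}
\end{proposition}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership is Lemma~\ref{lem:member}. For hardness, fix a problem in \Seq{k} and an instance of it. We construct a program such that every quiet $\delta$-run yields a solution. Proposition~\ref{prop:programs} then completes the reduction.

\paragraph{Chains and modules.} A \emph{chain} is a sequence $k=\ell_0>\ell_1>\cdots>\ell_h=1$ in which each number divides the previous one. The \emph{level} of a prime $p\mid k$ is the least $i$ such that $p$ divides $\ell_{i-1}/\ell_i$. For each chain, sort the prime divisors of $k$ by level as $p_1,\ldots,p_m$, and fix an algorithm for our problem that makes its calls in this order. The program has one \emph{module} for every chain and every $t\in[m]$. If $p_t$ has level $i$, the module uses the type $(\ell,s)=(\ell_{i-1},\ell_i)$ for all its broadcasts and vetoes. Its number of players is $r=\ell/s$, a multiple of $p_t$.

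Each module will have $4k$ alarms. In addition, for every pair $(\ell,s)$ we apply Lemma~\ref{lem:veto} to a register with the constant instruction $1$. The number of alarms thus depends only on $k$, and Proposition~\ref{prop:programs} gives us $C$.

For a module, let $Y$ be the space of $r$-tuples of points of $[0,1]^{C\times k}$ with pairwise distances at least $1$. The labels of $r$ distinct coalitions form such a tuple, because some frame is clean. Take $d$, $\gamma$ and the tiles from Proposition~\ref{prop:field}. By Theorem~\ref{thm:known}(a), we may assume that the $t$-th call of the algorithm is to \DM{p_t^d}. Choose a polynomially large $n$ so that $L=2^n+1$ is large enough for all possible queries.

Finally, let $\zeta>0$ be a small constant, and let $\eta$ be a small constant multiple of $\zeta/n$. We use Lemma~\ref{lem:eval} with this $\eta$, and choose $\delta\leq\eta$ last. We write $\approx$ for equality up to an error that tends to $0$ with $\zeta$, uniformly over all instances. As there are finitely many tiles, the maps $(\alpha,\beta)$ have a common modulus of continuity, and they can be evaluated up to a small constant error from a fixed finite table.

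\paragraph{The registers of a module.} For every point $z$ of a fixed finite $\zeta$-net of $[0,1]^{C\times k}$, we broadcast $1-\|z-w\|$. This tells each player the distance from $z$ to the set of labels of the players.

For every coordinate $i\in[2d]$ there are registers $q'_0,\ldots,q'_n$ and their broadcasts $q_0,\ldots,q_n$. For $j\geq1$, the register $q'_j$ evaluates $\clip(q_j+\psi_j(q))$. The remaining registers evaluate circuits that begin with the following steps, and that output $0$ if a step fails.
\begin{enumerate}
\item Use Lemma~\ref{lem:snake}(a) to decode the registers $q$ into a point $x'\in[0,L]^{2d}$. Do the same for the earlier modules of the chain.
\item From the point $x'$ of each earlier module, read off the answer $\lfloor(x'_1+\frac12)/2\rfloor$. Run the algorithm with these answers to get its $t$-th query. Let $(\alpha,\beta)$ be the map of Proposition~\ref{prop:field} for this query.
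\item In a fixed finite $\zeta$-net of $Y$, find a tuple $y'$ whose first entry matches the processor's own label, and whose distances to all net points $z$ match the broadcast distances, both up to $3\zeta$.
\item Compute approximations $\tilde\alpha\approx\alpha(y',x')_1\in\Cx$ and $\tilde\beta\approx\beta(y',x')$.
\end{enumerate}
The register $q'_0$ of coordinate $i$ evaluates $\clip(q_0+\tilde\beta_i)$. Next, divide $[0,\gamma]$ into $k$ equal intervals. For each interval and each of the four functions $\pm\mathrm{Re}$ and $\pm\mathrm{Im}$, one register evaluates to $1$ if this function of $\tilde\alpha$ exceeds the midpoint of the interval, and to $0$ otherwise. We apply Lemma~\ref{lem:veto} to each of these $4k$ registers.

\paragraph{The chain of a quiet run.} Consider a quiet $\delta$-run. If some head were not balanced, a maximal such head would be well placed. Its players would not cover it, so the additional alarm for its type would go off. Hence all heads are balanced and well placed.

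Choose heads $[k]=H_0\supset H_1\supset\cdots\supset H_h$, each a child of the previous one, down to a singleton. Their sizes form a chain. We show by induction on $t$ that the $t$-th module of this chain holds a valid answer to the $t$-th query, and that steps 1 and 2 recover this answer at all processors properly inside its head. Here the head of the module is $H=H_{i-1}$, where $i$ is the level of $p_t$. The players of $H$ lie properly inside the heads of all earlier modules. By induction, they all compute the same, correct query in step 2.

\paragraph{The shared state.} For each coordinate, let $\bar q_j$ be the maximum of $q'_j$ over the players of $H$. By Lemma~\ref{lem:broadcast}, all processors properly inside $H$ have $q_j=\bar q_j\pm O(\delta)$. The functions $\psi_j$ are $2$-Lipschitz, so $\bar q_j=\clip(\bar q_j+\psi_j(\bar q))\pm O(\eta)$ for $j\geq1$. By Lemma~\ref{lem:snake}, there is a point $x\in[0,L]^{2d}$ such that the vector $\bar q$ of coordinate $i$ is within $O(n\eta)$ of $\Gamma(x_i)$. Moreover, every point $x'$ decoded by these processors satisfies $x'\approx x$.

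Let $y\in Y$ be the tuple of labels of the players. Step 3 succeeds at each player $G$, since a net point close to a suitable permutation of $y$ passes the check. Conversely, let $y'$ be any tuple that passes. The entries of $y$ and of $y'$ form sets at Hausdorff distance $O(\zeta)$, and both sets are $1$-separated. So $y'$ is within $O(\zeta)$ of a permutation of $y$ that puts $w(G)$ first. By Proposition~\ref{prop:field}(a), all evaluations at $G$ therefore have
\[
\tilde\alpha\approx\alpha(y,x)_G\qquad\text{and}\qquad\tilde\beta\approx\beta(y,x).
\]
For coordinate $i$ it follows that $\bar q_0\approx\clip(\bar q_0+\beta_i(y,x))$. There are three possibilities: $\beta_i(y,x)\approx0$; or $\beta_i(y,x)>0$ and $\bar q_0\approx1$; or $\beta_i(y,x)<0$ and $\bar q_0\approx0$. In the last two cases, Lemma~\ref{lem:snake}(b) gives $x_i\approx L$ or $x_i\approx0$, respectively, and then Proposition~\ref{prop:field}(c) again gives $\beta_i(y,x)\approx0$. Thus $\|\beta(y,x)\|<\gamma$ if $\zeta$ is small enough.

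\paragraph{The answer.} Suppose that $\|\alpha(y,x)\|\geq\gamma$. Then one of the functions $\pm\mathrm{Re},\pm\mathrm{Im}$ is at least $\gamma$ on the coordinate of some player. The coordinates sum to $0$, so it is at most $0$ on that of another player. There are at most $k-2$ further players, so one of the $k$ intervals has no player's value in its interior. For small $\zeta$, the corresponding register is within $\eta$ of $0$ or $1$ at every player, and both values occur. By Lemma~\ref{lem:veto} its alarm goes off, a contradiction.

Hence $\|\alpha(y,x)\|<\gamma$. By Proposition~\ref{prop:field}(d), $x_1\in[2v,2v+1]$ for a valid answer $v$. Every $x'\approx x$ has $\lfloor(x'_1+\frac12)/2\rfloor=v$, which completes the induction.

We can thus read valid answers to all $m$ queries from the run in polynomial time. Given these answers, the algorithm outputs a solution to our instance.
\end{proof}

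\section{Conclusion and Further Directions}
We have determined the complexity of \NS{k} for every fixed $k$. It depends only on the set of prime divisors of $k$, and it is exactly the complexity of running Alon's recursion in an order of one's choice.

The degree of the polynomial in our reduction grows extremely fast with $k$, and some colours have polynomially many beads. It would be interesting to know whether hardness persists with constantly many beads per colour. We also leave open the complexity of unfair splitting between two thieves with the optimal number of cuts~\cite{GL}. Finally, our necklaces are far from separable, and our result does not decide the question behind~\cite{SSW}, whether $\alpha$-Ham Sandwich is $\mathsf{UEOPL}$-complete.

\appendix

\section{Proving Proposition~\ref{prop:field}}\label{app:field}
We first show that a vector field of degree $p^d$ can be made free of zeros with the help of $\alpha$. We then draw the instance as a vector field whose local degrees are divisible by $p^d$, except at solutions.

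We use two classical facts. By Hopf's theorem, self-maps of a sphere of positive dimension are homotopic if they have the same degree. In particular, a map of degree $0$ extends to the ball. Second, the greatest common divisor of $\binom r1,\ldots,\binom r{r-1}$ is $q$ if $r$ is a power of a prime $q$, and is $1$ otherwise~\cite{Ram}. Since $p\mid r$, it divides $p$.

\subsection{Absorbing a Degree}
In this subsection $|\cdot|$ is the Euclidean norm. Let $D$ be the unit ball of $V$, and $\Delta$ the unit disc of $\Cx$. The group $\Sigma_r$ acts on $V\times\Cx$ through the first factor.

\begin{lemma}\label{lem:step}
There is a continuous map $\Phi:D\times\Cx\to(V\times\Cx)\setminus\{0\}$ that equals $(a,u^p)$ at all points $(a,u)$ with $|u|\geq1$, and that is equivariant on $\partial D\times\Cx$.
\end{lemma}
\begin{proof}
On the sphere $\partial(D\times\Delta)$, the map $(a,u)\mapsto(a,u^p)$ is equivariant, has no zeros, and has degree $p$. Let $\varphi$ be any equivariant map without zeros on this sphere, and let $0<j<r$. We show how to change its degree by $\pm\binom rj$, keeping these properties and changing it only inside $\partial D\times\operatorname{int}\Delta$.

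Choose $a\in\partial D$ whose first $j$ coordinates agree and whose last $r-j$ coordinates agree. The point $z=(a,0)$ has stabiliser $G=\Sigma_j\times\Sigma_{r-j}$. A small $G$-invariant neighbourhood $O$ of $z$ has $\binom rj$ disjoint translates, and can be identified $G$-equivariantly with the unit ball of $z^\perp$.

The vector $\varphi(z)$ is also fixed by $G$. Hence $z^\perp$ and $\varphi(z)^\perp$ are isomorphic representations of $G$, via the reflection that exchanges the directions of $z$ and $\varphi(z)$. Inverse stereographic projection therefore gives a $G$-equivariant map $\omega$ from the ball $O$ onto the sphere of radius $|\varphi(z)|$ that sends $\partial O$ to $\varphi(z)$ and has degree $\pm1$. Both signs are available, since we can precompose with complex conjugation in the factor $\Cx\subseteq z^\perp$.

For $t\in O$, replace $\varphi(t)$ by $\omega(2t)$ if $|t|\leq\frac12$, and by $\varphi((2|t|-1)t/|t|)$ otherwise. Extend this change to the translates of $O$ by equivariance. The group $\Sigma_r$ acts complex-linearly and thus preserves orientations. So all translates change the degree in the same direction, as required.

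Finitely many such changes bring the degree from $p$ to $0$. The resulting map extends to $D\times\Delta$ without zeros. For $|u|\geq1$ we use the given formula.
\end{proof}

\begin{lemma}\label{lem:absorb}
There is $d\geq1$ with the following property. Let $Q$ be a closed $2d$-dimensional ball, and let $b:\partial Q\to\Reals^{2d}\setminus\{0\}$ be continuous with degree divisible by $p^d$. Then there is a continuous map $(\alpha,\beta):Y\times Q\to V\times\Reals^{2d}$ without zeros that satisfies Proposition~\ref{prop:field}(a) and equals $(0,b)$ on $Y\times\partial Q$.
\end{lemma}
\begin{proof}
Every point of $Y$ has a neighbourhood whose $r!$ translates are disjoint. By compactness, there are invariant continuous functions $\lambda_1,\ldots,\lambda_d:Y\to[0,1]$ without a common zero, and equivariant locally constant maps $g_c:\{\lambda_c>0\}\to\Sigma_r$.

For $y\in Y$ and $u\in(2\Delta)^d$, set $\alpha_0=0$, and for $c=1,\ldots,d$ define
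\begin{align*}
\rho_c&=|\alpha_{c-1}|+\lambda_c(y),\\
(\alpha_c,\beta'_c)&=\rho_c\cdot g_c(y)\,\Phi\big(g_c(y)^{-1}\alpha_{c-1}/\rho_c,\ u_c\big),\\
\beta_c&=\beta'_c+\max\{0,|u_c|-1\}\,u_c^p .
\end{align*}
If $\rho_c=0$, we set $(\alpha_c,\beta'_c)=0$. If $\lambda_c(y)=0<\rho_c$, then the first argument of $\Phi$ lies in $\partial D$, so every choice of $g_c(y)$ gives the same value. These maps are therefore continuous. Each $\alpha_c$ is equivariant and each $\beta_c$ is invariant.

The map $(\alpha_d,\beta_1,\ldots,\beta_d)$ has no zeros. Indeed, suppose that all $\beta_c$ vanish. If $\rho_c>0$, then $|u_c|<1$, since otherwise $\beta_c$ is a positive multiple of $u_c^p$. So $\beta'_c=0$, and thus $\alpha_c\neq0$. Some $\lambda_c(y)$ is positive, and it follows inductively that $\alpha_d\neq0$.

On the boundary of $(2\Delta)^d$ some $|u_c|$ equals $2$, and $\beta_c$ is a positive multiple of $u_c^p$. So the straight-line homotopy to $(0,u_1^p,\ldots,u_d^p)$ has no zeros there. Attaching this homotopy as a collar proves the lemma for one map of degree $p^d$. Precomposing with the cone over a self-map of the boundary sphere gives any multiple of this degree. By Hopf's theorem, a second collar turns the boundary values into $(0,b)$.
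\end{proof}

\subsection{Drawing the Instance}
Take $d$ from Lemma~\ref{lem:absorb}, and put $P=p^d$. Write $(i,j)$ for the square $[i,i+1]\times[j,j+1]$ of $[0,L]^2$, and place vertex $v$ in the square $(2v,2v)$. For every edge $\{v,v'\}$ with $v$ even, send one unit of flow from $(2v,2v)$ along the row to $(2v',2v)$, and then along the column to $(2v',2v')$. All flow along a given row or column belongs to the edges of one vertex. So the net flow between two adjacent squares can be computed in polynomial time. The net outflow is $\deg(v)$ at the square of an even vertex $v$, it is $-\deg(v)$ at the square of an odd vertex $v$, and it is $0$ elsewhere.

Let $h(t)=\max\{-1,1-2t\}$, and consider the field $h(x_1)+\mathrm{i}\,h(x_2)$ on the grid lines. It has no zeros there. Its winding number is $1$ around the square $(0,0)$, and $0$ around all other squares.

For each side shared by two squares, fix a direction of crossing, and let $f\in\{0,\ldots,P-1\}$ be the net flow in this direction modulo $P$. Along the side, multiply the field by a unit complex number that starts at $1$ and makes $f$ uniform full turns. Orient the turns so that the winding number drops by $f$ for the square being left, and rises by $f$ for the square being entered. Vertex $0$ has degree $1$. So afterwards the winding number of a square is divisible by $P$, unless the square holds a solution.

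Extend the field linearly along rays to each square, with value $0$ at the centre. Append the coordinates $h(x_3),\ldots,h(x_{2d})$ to obtain a continuous map $b:[0,L]^{2d}\to\Reals^{2d}$. It has no zeros on the boundary of any unit cube. Its degree there is either $0$ or, up to sign, the winding number of the underlying square. Up to translation, $b$ has only finitely many different restrictions to unit cubes, and this finite list does not depend on the instance.

For each restriction whose degree is divisible by $P$, fix a tile given by Lemma~\ref{lem:absorb}. For each other restriction, use the tile $(0,b)$. All tiles equal $(0,b)$ over the boundaries of the cubes, so they fit together to a continuous map satisfying (a) and (b). Property (c) holds because the field was not changed on the boundary of $[0,L]^2$. Finally, let $\gamma>0$ be the minimum of $\max\{\|\alpha\|,\|\beta\|\}$ over the finitely many tiles of the first kind. Then (d) holds as well. \qed

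\section{Proofs of Lemmas~\ref{lem:eval} and~\ref{lem:snake}}\label{app:tools}
\begin{proof}[Proof of Lemma~\ref{lem:eval}]
We take $2m+1$ samples. Sample $t\in[2m+1]$ compares every input with the thresholds $\big(l+\frac{t}{2m+2}\big)\eta$ for $0\leq l<1/\eta$. Each comparison is a local instruction that rises linearly from $0$ to $1$ on an interval of length $\eta/(4m+4)$ centred at the threshold. These intervals are disjoint, so each input lies in an interval of at most one sample. Hence at least $m+1$ samples obtain, up to error $\delta$ per bit, the unary encoding of a grid point $z'$ with $\|z'-z\|\leq\eta$.

Each sample evaluates $\Psi$ gate by gate. Every gate first applies $t\mapsto\clip(2t-\frac12)$ to its inputs, so errors in the bits do not accumulate. The sample then adds up the leading output bits to obtain $\Psi(z')$ up to error $\eta/2$. The output register is the median of the $2m+1$ results, computed by a sorting network of minima and maxima. Most samples are correct, so the median lies within $\eta/2$ of the required interval. The additions and the sorting contribute a further error of $\delta$ times a polynomial.
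\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:snake}]
The reflected Gray code is a Hamiltonian path in $\{0,1\}^n$ from $00\ldots0$ to $10\ldots0$. It uses an edge in direction $j<n$ exactly if the bits after position $j$ are $10\ldots0$, and it uses all edges in direction $n$. The path $\Gamma$ starts at the origin and raises $q_0$ to $\frac12$. It then follows the Gray code in the other coordinates, and finally raises $q_0$ to $1$. Each of these $2^n+1$ segments takes one unit of time. This gives (b).

Consecutive segments are perpendicular and have length at least $\frac12$. Any other two segments are at distance $1$, since disjoint faces of the cube differ in a coordinate that is fixed on both. This gives the inequality in (a). To find a nearest point, round $q_1,\ldots,q_n$ to a vertex, compute its position in the Gray code, and inspect the two segments at this vertex.

For (c), note that $\psi_j>\eps$ forces $q_j\geq1-\eps$, and $\psi_j<-\eps$ forces $q_j\leq\eps$. So $\phi_j>\eps$ implies $|\psi_j|\leq\eps$. We claim that, for $j\geq1$,
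\begin{equation}\label{eq:snake}
\phi_j>\eps\quad\Longrightarrow\quad\max_{l<j}\phi_l\leq j\eps .
\end{equation}
For $j=1$ this says $|\psi_1|\leq\eps$. For $j\geq2$, the numbers $\phi_{j-1}$ and $\max_{l\leq j-2}\phi_l$ differ by at most $\eps$. Either the first is at most $\eps$, or the second is at most $(j-1)\eps$ by induction. This proves~\eqref{eq:snake}.

If all $\phi_j$ are at most $(n+1)\eps$, then $q$ is that close to a vertex of the Gray code. Otherwise let $\phi_j>(n+1)\eps$. By~\eqref{eq:snake}, all earlier $\phi_l$ are at most $n\eps$, and all later ones are at most $\eps$. Thus $\psi_l<-\eps$, and so $q_l\leq\eps$, for all $l\geq j+2$. If $1\leq j<n$, then also $\psi_{j+1}>\eps$, so $q_{j+1}\geq1-\eps$. For $j\geq1$, the point $q$ is therefore close to an edge of the Gray code in direction $j$. For $j=0$, the coordinate $q_1$ is within $\eps$ of $0$ if $q_0<\frac12$, and within $\eps$ of $1$ if $q_0>\frac12$. So $q$ is close to the first or the last segment.
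\end{proof}

\end{document}
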